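# Exact asymptotics of the ordering temperature with non-local couplings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the 2D XY model, and more generally the $O(N)$ model with $N\ge2$, with couplings $1/r^{2+\sigma}$ as $\sigma$ approaches $2$ from below. We prove that magnetization appears at the inverse temperature $\beta_c=(N-1)\pi^{-2}\ln\frac1{2-\sigma}+O(\ln\ln\frac1{2-\sigma})$. We also determine the squared magnetization, and the spin correlation at all distances, up to an error $O(\ln\beta/\beta)$ that is uniform up to $\sigma=2$. For the XY model this locates the low-temperature end of the Berezinskii–Kosterlitz–Thouless (BKT) phase and shows that the self-consistent harmonic approximation gives it exactly to leading order.

## 1 Introduction

A harmonic approximation replaces an interacting spin system with a Gaussian one. The Gaussian couplings may be the bare ones, as in spin-wave theory, or they may be fixed variationally, as in the self-consistent harmonic approximation (SCHA). For slowly decaying interactions the two choices can predict different phases, and neither comes with an error estimate.

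A case in point is the Hamiltonian

$$H=-\frac12\sum_{x\ne y}J(x-y)\,S_x\cdot S_y,\qquad J(z)=|z|^{-2-\sigma},\tag{1}$$

where the $S_x$ are unit vectors in $\mathbb R^N$, $x\in\mathbb Z^2$, and $|z|$ is the Euclidean norm. For $N=2$ and nearest-neighbor couplings there is a BKT phase [1], with algebraic correlations and no magnetization [2,3]. Giachetti, Defenu, Ruffo and Trombettoni [4] applied the SCHA to (1). They concluded that BKT behavior persists above a threshold $\sigma^*\le2$, and left the region $\sigma<2$ open. We consider the approach to $\sigma=2$ from within that region, for three reasons.

*i)* The phase diagram is disputed. Renormalization-group studies place a BKT phase between the ordered and disordered ones for $7/4<\sigma<2$ [5,6], or for all $0<\sigma<2$ [7]. Simulations have instead been interpreted as showing a single transition [8] and, at $\sigma=2$, correlations decaying as a power of $\ln r$ [9,10].

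*ii)* The rigorous results do not locate the transition. There is order at low temperature for $\sigma<2$ [11,12] and none for $\sigma\ge2$ [13]. Algebraic upper bounds on correlations are available for $\sigma>2$, with slower bounds at $\sigma=2$ [14,15]. The infrared bound [12,16] gives $\beta_c\le N\pi^{-2}\ln\frac1{2-\sigma}+O(1)$.

*iii)* If the ordering temperature tends to zero in this limit, the SCHA can be tested quantitatively there.

Our main result is that, for every $N\ge2$,

$$\beta_c=\frac{N-1}{\pi^2}\ln\frac1{2-\sigma}+O\Big(\ln\ln\frac1{2-\sigma}\Big),\qquad\sigma\to2^-.\tag{2}$$

The factor $N-1$ is familiar from formal low-temperature expansions of long-range models [17]. Sections 2–4 bound the order from above, and Section 5 bounds it from below with the same constant. The results are collected in Sections 6 and 7.

## 2 Conditional magnetization with non-local couplings

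Throughout, $\delta=2-\sigma\in[0,1/10]$, with $1/0=\infty$, and

$$g=\frac{N-1}{\pi^2\beta},\qquad\varepsilon=\frac{\ln\beta}{\beta},\qquad u(\ell)=\big[1-g\ln\min(\ell,1/\delta)\big]_+\quad(\ell\ge1).\tag{3}$$

The constants $C$ and those in $O(\cdot)$ depend only on $N$. We assume that $\beta$ exceeds such a constant. In Sections 2–4, $\beta$ enters only as an upper bound on the strength of the interaction. The estimates there therefore also hold, with unchanged right-hand sides, for the weight $e^{-\beta'H}$ with any $\beta'\le\beta$.

The magnetization $m$ is the supremum of $|\mu(S_0)|$ over infinite-volume Gibbs measures $\mu$. Let $B_x(\ell)$ be the set of sites within distance $e^\ell$ of $x$. Let $r(\ell)$ be the supremum of $|\mu(S_0)|$ over Gibbs measures in $B_0(\ell)$, with the exterior spins frozen to arbitrary vectors of length at most one. By conditioning, $r$ is non-increasing and $m\le r(\ell)$.

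Adding a term $W$ to $\beta H$ changes the average of a function bounded by one by at most $\sup|W|$, because the derivative along $sW$ is a covariance. We use this to decouple distant spins.

Let $\mu$ be a Gibbs measure in a region containing $B_x(\ell)$ and $B_y(\ell)$, with $|x-y|\ge4e^\ell$. Let $Y_x$ be the conditional expectation of $S_x$ given the spins outside $B_x(\ell)$, so that $|Y_x|\le r(\ell)$. Condition on the spins outside both balls and take for $W$ the interaction between the balls. Without $W$ the balls are independent, and their central magnetizations differ from $Y_x$ and $Y_y$ by at most $\sup|W|$. Hence, for any orthogonal projection $P$,

$$|\mu(S_x\cdot PS_y)-\mu(Y_x\cdot PY_y)|\le C\beta e^{4\ell}|x-y|^{-2-\sigma}.\tag{4}$$

Balls of radius $|z|^{1/2}$ give

$$|\mu(S_x\cdot PS_{x+z})|\le r(\tfrac12\ln|z|)^2+C\beta|z|^{-\sigma},\tag{5}$$

which is trivially true for $|z|<16$ as well.

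## 3 Self-consistent bound on the magnetization

We use Mermin's classical inequality [18] in a thick annulus, keeping the factor $\mu(S_x\cdot PS_y)$ on each bond. This factor plays the role of the ratio $\tilde J/J$ of the SCHA.

Let $\ell\ge\beta^3$ and $\ell'=e^{1/\beta}\ell\le1/(\beta\delta)$. Let $A(\xi)$ be the radial function on $\mathbb R^2$ that equals $1$ for $\ln|\xi|\le\ell+\beta$, equals $0$ for $\ln|\xi|\ge\ell'-2$, and is linear in $\ln|\xi|$ in between. The width of this interval is

$$w=\ell'-\ell-\beta-2\ge(1-C/\beta)\,\ell'/\beta .$$

Let $a_x$ be the average of $A$ over the unit square centered at $x$. We have $\int|\nabla A|^2=2\pi/w$ and $\int A^2\le Ce^{2\ell'}/w^2$. Jensen's inequality and radial symmetry then give

$$\sum_x(a_{x+z}-a_x)^2\le\int\big(A(\xi+z)-A(\xi)\big)^2d^2\xi\le\min\Big(\frac{\pi|z|^2}{w},\frac{Ce^{2\ell'}}{w^2}\Big).\tag{6}$$

Take a Gibbs measure $\mu$ in $B_0(\ell')$. Choose an orthonormal basis $e_0,\dots,e_{N-1}$ with $\mu(S_0)=ve_0$ and $v\ge0$. For $\alpha\ge1$, let $P_\alpha$ project on the plane of $e_0$ and $e_\alpha$. Let $D_\alpha$ generate the rotation of every $S_x$ in this plane with angular velocity $a_x$, and put $\Xi_\alpha=\beta D_\alpha H$. Integration by parts gives $\mu(D_\alpha F)=\mu(F\,\Xi_\alpha)$. Taking $F=S_0\cdot e_\alpha$ and $F=\Xi_\alpha$, we obtain

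$$v=\mu\big((S_0\cdot e_\alpha)\,\Xi_\alpha\big),\qquad\mu(\Xi_\alpha^2)=\frac\beta2\sum_{x,z}J(z)(a_{x+z}-a_x)^2\,\mu(S_x\cdot P_\alpha S_{x+z}).\tag{7}$$

For $|z|\le e^{\ell'-2}$ and $a_{x+z}\ne a_x$, the balls needed in (5) lie in $B_0(\ell')$. For these bonds we use (5) and the first bound in (6). For longer bonds we bound the correlation by one and use the second bound in (6). Since $r$ is monotone and $\sum_{0<|z|\le e^s}|z|^{-2}=2\pi s+O(1)$, the result is

$$\mu(\Xi_\alpha^2)\le I:=e^{\delta\ell'}\,\frac{\pi^2\beta}{w}\,(\ell'\bar u+C\beta),\qquad\bar u=\frac1{\ell'}\int_0^{\ell'}r(s/2)^2\,ds.\tag{8}$$

Now let $Y$ be the conditional expectation of $S_0$ given the spins outside $B_0(\ell)$. The terms of $\Xi_\alpha$ that involve spins in this ball sum to at most $C\beta e^{2\ell-\sigma(\ell+\beta)}\le e^{-\beta}/2$ in absolute value. We may therefore replace $S_0$ by $Y$ in (7) with an error of at most $e^{-\beta}$. The Schwarz inequality gives $\mu((Y\cdot e_\alpha)^2)\ge(v-e^{-\beta})_+^2/I$. Moreover $\mu((Y\cdot e_0)^2)\ge v^2$ and $|Y|\le r(\ell)$. Summing over components,

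$$r(\ell)^2\ge v^2+(N-1)\,(v-e^{-\beta})_+^2/I .$$

We take the supremum over $\mu$. Since $\bar u\le1$, all relative errors $O(1/\beta)$ can be absorbed into an additive correction to $\bar u$. Thus, whenever $r(\ell')\ge1/(2\beta)$,

$$r(\ell)^2\ge r(\ell')^2\Big(1+\frac{g/\beta}{\bar u+C/\beta}\Big).\tag{9}$$

To iterate, set $\ell_j=\beta^3e^{j/\beta}$, $U_0=1$ and

$$U_{j+1}=U_j\Big(1+\frac{g/\beta}{U_j+K/\beta}\Big)^{-1},$$

where $K=C+2g\beta$ with the $C$ of (9). Note that $K$ depends only on $N$, that $0\le U_j-U_{j+1}\le g/\beta$, and that $U_{j+1}\ge U_j/2$.

Suppose that $r(\ell_i)^2\le U_i$ for all $i\le j$. Then $r(s/2)^2\le U_j+g\ln(2\ell_{j+1}/s)$ for $0<s\le\ell_{j+1}$, so $\bar u\le U_j+2g$ at $\ell'=\ell_{j+1}$. If $U_j\ge\beta^{-2}$ and $\ell_{j+1}\le1/(\beta\delta)$, it follows from (9) that $r(\ell_{j+1})^2\le U_{j+1}$. In the case $r(\ell_{j+1})<1/(2\beta)$, which (9) does not cover, this conclusion is immediate.

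The recursion can be rewritten as

$$U_j-U_{j+1}+\frac{K+g}{\beta}\,\frac{U_j-U_{j+1}}{U_j}=\frac g\beta .$$

Summing, and using $(U_j-U_{j+1})/U_j\le\ln(U_j/U_{j+1})$, we find $U_j\le1-g\ln\ell_j+C\varepsilon$ as long as $U_j\ge\beta^{-2}$. By monotonicity of $r$, for all $\ell\ge1$,

$$r(\ell)^2\le\max\big\{\beta^{-2},\ 1-g\ln\min(\ell,1/\delta)+C_1\varepsilon\big\}.\tag{10}$$

Here $C_1$ is chosen large enough to make the bound trivial for $\min(\ell,1/\delta)\le\beta^4$.

## 4 Onset of the algebraic decay

Eq. (10) makes $r$ small, but does not yet force $m=0$. Define

$$\ell_*=e^{(1+C_1\varepsilon)/g},\qquad\kappa=\frac1{\beta^2\ell_*}=\beta^{-C_2}e^{-\pi^2\beta/(N-1)},\tag{11}$$

and assume in this section that $\delta\le\kappa/48$. Then $r(\ell_*)\le1/\beta$ by (10). We claim that

$$r(\ell)\le e^{-\kappa\ell}\qquad\text{for all }\ell\ge\ell_*.\tag{12}$$

This is clear for $\ell\le1/\kappa$. It suffices to prove it at a larger $\ell$, assuming it on $[\ell_*,\ell/16]$.

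We use the complex rotation of McBryan and Spencer [2]. Put $L=e^\ell$ and

$$\varphi_x=\min\{\max(|x|,L^{1/4}),L^{1/2}\},\qquad a_x=8\kappa\ln(L^{1/2}/\varphi_x),\qquad\Delta_{xy}=\cosh(a_x-a_y)-1 .$$

Let $\mu$ be a Gibbs measure in $B_0(\ell)$, and let $P$ project on a plane containing $\mu(S_0)$. Shift the angle of each spin in this plane by $ia_x$ and take absolute values. Since $a_0=2\kappa\ell$,

$$|\mu(S_0)|\le e^{-2\kappa\ell}\mu(e^\Psi)\le e^{-2\kappa\ell+\mu_\Psi(\Psi)},\qquad\Psi=\frac\beta2\sum_{x,y}J(x-y)\Delta_{xy}\,S_x\cdot PS_y.\tag{13}$$

Here $\mu_\Psi$ is the probability measure proportional to $e^\Psi\mu$. The second inequality follows from the convexity of $s\mapsto\ln\mu(e^{s\Psi})$.

For $0\le\gamma\le1$ one has $\cosh\gamma t-1\le\gamma^2(\cosh t-1)$, and so $\Delta_{xy}\le32\kappa^2(\varphi_x-\varphi_y)^2/(\varphi_x\varphi_y)$. Also $|\varphi_x-\varphi_y|\le|x-y|$, and $\Delta_{xy}=0$ unless one of the two sites has norm below $L^{1/2}$. The sums $\sum_{|x|\le2L^{1/2}}\varphi_x^{-2}\le C\ell$ and $\sum_{|x|\le L^{1/2}}\varphi_x^{-1}\le CL^{1/2}$ then give

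$$\sum_x\Delta_{x,x+z}\le C\kappa^2\min(\ell|z|^2,L).\tag{14}$$

Pointwise, $\Delta_{x,x+z}\le\min(|z|^2L^{-1/2},L^{1/4})\le|z|^{3/2}L^{-5/16}$. Hence the terms of $\Psi$ that involve a given site total at most $C\beta L^{-5/16}$.

Consider a bond with $\Delta_{x,x+z}\ne0$ and $|z|\le L^{3/4}$. The balls of radius $|z|^{1/12}$ around its ends lie in $B_0(\ell)$. The terms of $\Psi$ that touch them total at most $C\beta L^{-3/16}\le C\beta|z|^{-1/4}$. We condition on the spins outside these balls, remove those terms and apply (4). This gives

$$|\mu_\Psi(S_x\cdot PS_{x+z})|\le r(\tfrac1{12}\ln|z|)^2+C\beta|z|^{-1/4},$$

which is again trivial for bounded $|z|$. By (14), the longer bonds contribute at most $C\beta\kappa^2L^{1-3\sigma/4}\le C\beta\kappa^2$ to $\mu_\Psi(\Psi)$. Summing over the shells $e^n\le|z|<e^{n+1}$, we get

$$\mu_\Psi(\Psi)\le C\beta\kappa^2\ell\Big[\beta+\sum_{0\le n\le3\ell/4}e^{\delta n}r(n/12)^2\Big].$$

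The terms with $n<12\ell_*$ sum to at most $C\ell_*$. For the others, $r(n/12)\le1/\beta$ and the inductive hypothesis together give $r(n/12)^2\le\beta^{-3/2}e^{-\kappa n/24}$. They therefore sum to at most $C\beta^{-3/2}/\kappa$. As $\ell_*\ge\beta$, we conclude that $\mu_\Psi(\Psi)\le C\beta^{-1/2}\kappa\ell\le\kappa\ell$. With (13), this proves (12).

It follows that, for $\delta\le\kappa/48$ and every infinite-volume Gibbs measure,

$$m=0,\qquad|\mu(S_x\cdot S_{x+z})|\le2|z|^{-\kappa}.\tag{15}$$

For $\ln|z|\ge2\ell_*$ this is a consequence of (5) and (12). For smaller $|z|$ the right-hand side exceeds one.

## 5 Infrared bound with $N-1$ components

Let $\langle\cdot\rangle$ be any limit of Gibbs measures on even tori with periodized couplings. It is a translation-invariant Gibbs measure. The couplings (1) are reflection positive: they are positive mixtures of the functions $K_0(M|z|)=\int\frac{dp}{2E}e^{ipz_2-E|z_1|}$, with $E=\sqrt{M^2+p^2}$. Gaussian domination [12,16] therefore holds. For finitely supported $h:\mathbb Z^2\to\mathbb R^N$ with $\sum_xh_x=0$, it states that

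$$\big\langle e^{\sum_xh_x\cdot S_x}\big\rangle\le\exp\Big(\frac12\int_k\frac{|\hat h(k)|^2}{\beta\omega(k)}\Big),\qquad\omega(k)=\sum_zJ(z)(1-\cos k\cdot z),\tag{16}$$

where $\int_k=\int_{[-\pi,\pi]^2}d^2k/(2\pi)^2$.

Write $s=\ln(1/|k|)$. In $\omega$ we keep the nearest neighbors, or the terms with $|z|\le1/|k|$, and use $1-\cos t\ge t^2/2-t^4/24$ and the square symmetry. This yields

$$\omega(k)\ge C^{-1}|k|^2\Big(1+\int_0^{s_+}e^{\delta s'}ds'\Big),\qquad\omega(k)\ge\frac\pi2|k|^2(s-C).\tag{17}$$

We use the second bound for $C+1\le s\le\min(\ln L,1/\delta)$ and the first elsewhere. Integration in polar coordinates gives, for $L\ge3$,

$$\int_k\frac{\min(1,L^2|k|^2)}{\beta\omega}\le\frac{\ln\min(\ln L,1/\delta)+C}{\pi^2\beta}.\tag{18}$$

The first bound in (17) alone gives

$$\int_k\frac{\min\big(L^2|k|^2,\,L^{-2}|k|^{-2}\big)}{\beta\omega}\le\frac C{\beta\ln L}.\tag{19}$$

In the rest of this section, all side lengths are powers of two. Let $M_L$ be the average spin in a square of side $L$, and put

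$$\chi_L(k)=\prod_{i=1,2}\frac{\sin^2(Lk_i/2)}{L^2\sin^2(k_i/2)},\qquad V(L)=\int_k\frac{1-\chi_L}{\beta\omega}.$$

We have $\chi_{2L}\le\chi_L\le C/(L|k|)^2$ and $1-\chi_L\le\min(1,L^2|k|^2)$. So $V$ is increasing and is bounded by (18), while $V(2L)-V(L)\le C/(\beta\ln L)$ by (19).

The usual consequence of (16) is $\langle|M_L|^2\rangle\ge1-NV(L)$. We will replace $N$ by $N-1$. Read from large to small scales, block spins form a martingale that ends on the unit sphere. Radial steps do not help a martingale to reach the sphere with certainty, so only the transverse directions should count. This mechanism is the one behind the stochastic representation of mean curvature flow [19].

We first bound the covariance of one step. Divide a square $Q$ of side $L'$ into $n$ squares $b$ of side $L\ge1$, and define

$$X_b=M_b-M_Q,\qquad\Sigma=\frac1n\sum_bX_bX_b^{\mathsf T},\qquad t=V(L')-V(L),$$

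where $M_b$ and $M_Q$ are the average spins. Assume that $\ln L'\ge\beta^{24}$ and $t\le1$.

For a unit vector $e$, put $\xi=(n^{-1/2}e\cdot X_b)_b$, so that $|\xi|^2=e\cdot\Sigma e$. By (16), $\langle e^{y\cdot\xi}\rangle\le e^{y\cdot\Gamma y/2}$ for a positive semidefinite matrix $\Gamma$ of trace $\int_k(\chi_L-\chi_{L'})/(\beta\omega)=t$.

If $|y|=1$, the corresponding $h$ is supported in $Q$, has zero sum and satisfies $\sum_x|h_x|^2\le L'^{-2}$. In particular $|\hat h(k)|\le CL'|k|$. For $|k|\le1/L'$ we use (19). For $|k|>1/L'$ we use Parseval's identity and $\omega\ge C^{-1}L'^{-2}\ln L'$. Together these give $\|\Gamma\|\le\lambda:=C\beta^{-25}$. Averaging over Gaussian $y$, as in [20], we obtain

$$\langle e^{\nu\,e\cdot\Sigma e}\rangle\le\det(1-2\nu\Gamma)^{-1/2}\le e^{\nu t+2\nu^2\lambda t}\qquad(0\le\nu\le1/(4\lambda)).$$

Take a $\beta^{-12}$-net of unit vectors with at most $(3\beta^{12})^N$ points. Let $Z$ be the maximum of $e\cdot\Sigma e$ on it, so that $\|\Sigma\|\le(1+4\beta^{-12})Z$. Jensen's inequality gives

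$$\langle(Z-t)_+\rangle\le\nu^{-1}\ln\big(1+\langle e^{\nu(Z-t)}\rangle\big)\le C\nu^{-1}\ln\beta+2\nu\lambda t .$$

The choice $\nu=\beta^{25/2}/(\sqrt t+\beta^{-12})$ leads to

$$\big\langle(\|\Sigma\|-t)_+\big\rangle\le C\beta^{-12}\big(\sqrt t+\beta^{-12}\big).\tag{20}$$

We also need a third moment. The test function defining $X_b$ satisfies

$$|\hat h|^2\le C\min(L'^2|k|^2,\chi_L)\le C(\chi_L-\chi_{L'})+C\min\big(L'^2|k|^2,L'^{-2}|k|^{-2}\big).$$

By (16) and (19), each component of $X_b$ is sub-Gaussian with variance parameter $C(t+\beta^{-25})$. Hence

$$\langle|X_b|^3\rangle\le C\beta^{-18}\qquad\text{if }t\le\beta^{-12}.\tag{21}$$

We now introduce the barrier function

$$\Phi(M,R)=R^3d^3,\qquad d=(R-|M|^2)_+,\qquad|M|\le1,\quad0\le R\le1 .$$

Its second derivatives are Lipschitz, and

$$\partial_R\Phi=3R^3d^2+3R^2d^3,\qquad\tfrac12\nabla_M^2\Phi=-3R^3d^2\,\mathbb 1+12R^3d\,MM^{\mathsf T}.$$

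The last matrix has the eigenvalue $-3R^3d^2$ with multiplicity $N-1$, and the radial eigenvalue $-3R^3d\,(d-4|M|^2)$. For $d>0$ one has $d^2/R\ge R-2|M|^2\ge d-4|M|^2$, so the radial eigenvalue is at least $-3R^2d^3$. The negative eigenvalues thus total at most $(N-1)\partial_R\Phi$ in absolute value, and

$$\tfrac12\operatorname{tr}(\Sigma\nabla_M^2\Phi)\ge-(N-1)\|\Sigma\|\,\partial_R\Phi .$$

We expand around $(M_Q,R)$ and use $\sum_bX_b=0$. For $R+(N-1)t\le1$,

$$\frac1n\sum_b\Phi\big(M_b,R+(N-1)t\big)\ge\Phi(M_Q,R)-C(\|\Sigma\|-t)_+-Ct^{3/2}-\frac Cn\sum_b|X_b|^3.\tag{22}$$

Let $L_0$ be the smallest side length with $\ln L_0\ge\beta^{24}$, so that $V(L_0)\le C\varepsilon$. Put

$$R(L)=1-(N-1)V(L)-V(L_0),$$

and consider $L\ge L_0$ with $R(L)\ge1/\beta$. Beyond $L_0$, doubling the side changes $V$ by at most $C\beta^{-25}$. We can therefore choose $L_0<L_1<\dots<L_p=L$ with $V(L_{j+1})-V(L_j)\le\beta^{-12}$ and $p\le C\beta^{12}$. By (20)–(22), the average $\langle\Phi(M_{L_j},R(L_j))\rangle$ increases by at most $C\beta^{-18}$ at each step.

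For the initial value, divide a square of side $L_0$ into single sites. Then $1-|M_{L_0}|^2=\operatorname{tr}\Sigma\le N\|\Sigma\|$, while $R(L_0)=1-NV(L_0)$. So $\Phi\le N(\|\Sigma\|-V(L_0))_+$, whose average is at most $C\beta^{-12}$ by (20).

Altogether $\langle\Phi(M_L,R(L))\rangle\le C\beta^{-6}$. Since $R(L)\ge1/\beta$, Jensen's inequality gives $\langle|M_L|^2\rangle\ge R(L)-C/\beta$. This last bound is trivial when $R(L)<1/\beta$, and for $L<L_0$ the usual infrared bound suffices. With (18) we arrive at

$$\langle|M_L|^2\rangle\ge u(\ln L)-C\varepsilon\qquad\text{for all side lengths }L\ge4.\tag{23}$$

## 6 Results

The bounds (10) and (23) match. *For every $N\ge2$ and all large $\beta$, uniformly in $\sigma\in[19/10,2]$ and $|z|\ge3$,*

$$m^2=\Big[1-\frac{N-1}{\pi^2\beta}\ln\frac1{2-\sigma}\Big]_++O\Big(\frac{\ln\beta}\beta\Big),\tag{24}$$

$$\langle S_0\cdot S_z\rangle=\Big[1-\frac{N-1}{\pi^2\beta}\ln\min\Big(\ln|z|,\frac1{2-\sigma}\Big)\Big]_++O\Big(\frac{\ln\beta}\beta\Big).\tag{25}$$

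The upper bound in (24) is (10) with $\ell\to\infty$. For the lower bound, recall that the ergodic components of $\langle\cdot\rangle$ are Gibbs measures [21]. The ergodic theorem gives $\lim_L\langle|M_L|^2\rangle\le m^2$, and (23) applies.

To prove (25), put $\ell=\ln|z|$. If $\ell<\beta$, then $u(\ell)=1-O(\varepsilon)$, while $\langle|S_0-S_z|^2\rangle\le C\varepsilon$ by (16) and (18).

If $\ell\ge\beta$, define $Y_x$ using the balls $B_x(\ell/2)$. Let $\bar Y$ be the average of $Y_x$ over a square $Q$ whose side is a power of two in $[|z|^2,2|z|^2)$. By (4), $\langle Y_x\cdot Y_y\rangle=\langle S_x\cdot S_y\rangle+O(1/\beta)$ whenever $|x-y|\ge|z|$. This covers all but a fraction $C|z|^{-2}$ of the pairs in $Q$. Since $u$ changes by $O(g)$ when $\ell$ is multiplied by a constant, (10) and (23) give

$$u(\ell)-C\varepsilon\le\langle|\bar Y|^2\rangle\le\langle|Y_0|^2\rangle\le u(\ell)+C\varepsilon .$$

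Thus the average over $x\in Q$ of $\langle|Y_x-\bar Y|^2\rangle$ is $O(\varepsilon)$. At least half of the sites $x\in Q$ have $x+z\in Q$, so translation invariance gives $\langle|Y_0-Y_z|^2\rangle=O(\varepsilon)$. Consequently $\langle Y_0\cdot Y_z\rangle=u(\ell)+O(\varepsilon)$, which proves (25).

At $\sigma=2$, Eq. (25) says that order is lost at the distance given by $\ln\ln|z|=\pi^2\beta/(N-1)+O(\ln\beta)$. Beyond it, (15) imposes algebraic decay. The exponent $\kappa$ in the uniform bound (15) is optimal up to a power of $\beta$. Indeed, (25) gives $\langle S_0\cdot S_z\rangle\ge1/\beta$ for $1<\ln|z|\le\beta^{-C}e^{1/g}$.

This clarifies the logarithmic law of Refs. [9,10]. Bare spin-wave theory gives $(\ln|z|)^{-g}$, which agrees with (25) to first order in $g\ln\ln|z|$ and fails when this quantity is of order one. At low temperature, the distances needed to see the difference are far beyond the reach of simulations.

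## 7 Estimate of $T_c$

Let $\beta_\circ=(N-1)\pi^{-2}\ln(1/\delta)$. *For all sufficiently small $\delta>0$,*

$$m=0\ \text{ for all }\beta\le\beta_\circ-C\ln\beta_\circ,\qquad m>0\ \text{ for all }\beta\ge\beta_\circ+C\ln\beta_\circ.\tag{26}$$

The second statement follows from (24), which gives $\beta m^2\ge\beta-\beta_\circ-O(\ln\beta)$. For the first, take $\beta=\beta_\circ-C\ln\beta_\circ$ with $C$ large. Then (11) gives $\kappa\ge48\delta$, so (15) holds at this $\beta$ and, as noted in Section 2, at all smaller ones.

This proves (2), whether $\beta_c$ is defined as $\inf\{\beta:m>0\}$ or as $\sup\{\beta:m=0\}$. In terms of $T=1/\beta$ and $T_c=1/\beta_c$, Eq. (24) becomes $m^2=[1-T/T_c]_++O(T\ln(1/T))$ for small $T$ and small $\delta$.

For the XY model, Ginibre's inequality [22] bounds $\langle S_0\cdot S_z\rangle$ below by the nearest-neighbor correlation. The latter is at least $C^{-1}/|z|$ whenever $\beta$ exceeds the finite nearest-neighbor transition point $\beta_{nn}$ [3,23]. Therefore

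$$\frac1{C|z|}\le\langle S_0\cdot S_z\rangle\le\frac2{|z|^{\kappa}},\qquad m=0,\qquad\text{for }\beta_{nn}<\beta\le\beta_\circ-C\ln\beta_\circ,\tag{27}$$

with $\kappa$ evaluated at the right endpoint. This is the intermediate BKT phase predicted in [5]. If $\sigma^*$ denotes the threshold for its existence, then $\sigma^*<2$. By (26) and (27), the phase ends at a temperature asymptotic to $\pi^2/\ln\frac1{2-\sigma}$, twice the lower bound supplied by the usual infrared estimate.

We close with a heuristic comparison, which is not used in any proof. Keep only the logarithmic terms in the SCHA equation of [4]. For the ratio $U=\tilde J/J$ and the stiffness $\rho$ at distance $e^\ell$, one finds

$$\frac{d\rho}{d\ell}=y:=\frac\pi2\beta e^{\delta\ell}U,\qquad\frac{dU}{d\ell}=-\frac U{2\pi\rho},$$

which is the vortex-free flow of [5,6]. The quantity $y-\delta\rho+\frac1{2\pi}\ln\rho$ is conserved. The flow starts from $y=\pi\beta/2+O(1)$ and $\rho$ of order $\beta$, and the separatrix ends at $y=0$, $\rho=1/(2\pi\delta)$. Hence the SCHA predicts

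$$\pi^2\beta_c=\ln(1/\delta)-\ln\ln(1/\delta)+O(1).$$

The leading term is the one proved above. The second suggests that the order of the error in (2) cannot be improved.

## 8 Conclusions

We have determined the ordering temperature of the 2D $O(N)$ model with couplings $1/r^{2+\sigma}$ as $\sigma\to2^-$, including its exact constant. The same analysis gives the magnetization curve and the correlation function at all distances, with a uniform error bound. Two estimates meet to produce these results: a Mermin–Wagner inequality in which the stiffness is bounded self-consistently, and an infrared bound in which only the $N-1$ transverse components count.

The method leaves a window of width $O(\ln\ln\frac1{2-\sigma})$ in $\beta$ unresolved, so it does not describe the singularity at $T_c$. It gives no matching lower bound on the asymptotic decay inside the BKT phase. It also does not decide whether that phase extends down to $\sigma=7/4$.

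## References

[1] V. L. Berezinskii, Sov. Phys. JETP **34**, 610 (1972); J. M. Kosterlitz and D. J. Thouless, J. Phys. C **6**, 1181 (1973).

[2] O. A. McBryan and T. Spencer, Commun. Math. Phys. **53**, 299 (1977).

[3] J. Fröhlich and T. Spencer, Commun. Math. Phys. **81**, 527 (1981).

[4] G. Giachetti, N. Defenu, S. Ruffo and A. Trombettoni, EPL **133**, 57004 (2021); arXiv:2012.14896.

[5] G. Giachetti, N. Defenu, S. Ruffo and A. Trombettoni, Phys. Rev. Lett. **127**, 156801 (2021); G. Giachetti, A. Trombettoni, S. Ruffo and N. Defenu, Phys. Rev. B **106**, 014106 (2022).

[6] G. Giachetti, arXiv:2610.10171.

[7] L. Walther, J. Willsher and J. Knolle, Phys. Rev. Lett. **136**, 227102 (2026).

[8] T. Xiao, D. Yao, C. Zhang, Z. Fan and Y. Deng, Chin. Phys. Lett. **42**, 070002 (2025); D. Yao, T. Xiao, C. Zhang, Y. Deng and Z. Fan, Phys. Rev. B **112**, 144429 (2025).

[9] X. Pan, Z. Fan and Y. Deng, arXiv:2609.39267.

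[10] *Finite-temperature phase transition and logarithmic quasi-long-range order in the two-dimensional long-range Heisenberg model*, arXiv:2512.01956.

[11] H. Kunz and C.-E. Pfister, Commun. Math. Phys. **46**, 245 (1976).

[12] J. Fröhlich, R. Israel, E. H. Lieb and B. Simon, Commun. Math. Phys. **62**, 1 (1978).

[13] C.-E. Pfister, Commun. Math. Phys. **79**, 181 (1981).

[14] A. Messager, S. Miracle-Solé and J. Ruiz, Ann. Inst. H. Poincaré A **40**, 85 (1984).

[15] M. Gagnebin and Y. Velenik, Commun. Math. Phys. **332**, 1235 (2014).

[16] J. Fröhlich, B. Simon and T. Spencer, Commun. Math. Phys. **50**, 79 (1976).

[17] J. M. Kosterlitz, Phys. Rev. Lett. **37**, 1577 (1976); J. Sak, Phys. Rev. B **15**, 4344 (1977).

[18] N. D. Mermin, J. Math. Phys. **8**, 1061 (1967).

[19] R. Buckdahn, P. Cardaliaguet and M. Quincampoix, SIAM J. Math. Anal. **33**, 827 (2001); H. M. Soner and N. Touzi, Ann. Probab. **31**, 1145 (2003).

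[20] D. Hsu, S. M. Kakade and T. Zhang, Electron. Commun. Probab. **17**, no. 52 (2012).

[21] H.-O. Georgii, *Gibbs Measures and Phase Transitions* (de Gruyter, 1988), Chapter 14.

[22] J. Ginibre, Commun. Math. Phys. **16**, 310 (1970).

[23] D. van Engelenburg and M. Lis, Commun. Math. Phys. **399**, 85 (2023), Theorem 1.
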